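\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\T}{\mathcal T}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\dem}{\noindent\underline{\bf Proof:} }
\newcommand{\fin}{\hfill$\bullet$\medskip}

\begin{document}

\title{Singular Severi varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\def\thefootnote{\relax}
\footnotetext{{\it AMS mathematical classification\/}: 14M07, 14N07, 14M10, 14M17.}}

\begin{center}
\bf Abstract
\end{center}

F. Zak proved that a smooth non-degenerate complex variety $X^n\subset\p^m$ can be
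projected isomorphically to $\p^{m-1}$ only if $m\geq\frac32n+2$, and that equality
holds for exactly four varieties, the Severi varieties (cf \cite{zak}). P.-E. Chaput
recovered this list by showing first that these varieties must be homogeneous
\cite{chaput}. In this article we remove the smoothness hypothesis.

Let $X^n\subset\p^m$ have arbitrary singularities. Suppose that it can be projected
isomorphically and that its secant variety $\Sec(X)$ is a hypersurface. We prove that
$m\geq\frac32n+2$, and that {\it if equality holds, then $\Sec(X)$ is a cubic, and the
projection from its vertex maps $X$ onto one of the four Severi varieties}
(theorem \ref{main}). The vertex is empty exactly when $X$ is smooth. Singular
examples exist in every even dimension $n\geq4$.

For local complete intersections no hypothesis on $\Sec(X)$ is needed, so that
Hartshorne's conjecture on linear normality holds for all of them. Those which reach
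the bound and are smooth in codimension two are the four classical varieties. For
hypersurface singularities the list is longer, and we determine it: one must add an
explicit series of fourfolds in $\p^8$, of degrees $6,10,14,\dots$, which includes
varieties of general type (theorem \ref{lci}). The same list holds for all local
complete intersections of dimension at most $8$. In higher dimension one case
remains open; it is described at the end.

Earlier results on singular varieties are of a different kind. Zak's bound
$m\geq\frac12(3n+3-\dim\Sing X)$ weakens as the singular locus grows
\cite[II.2.11]{zak}. L. Chiantini and C. Ciliberto replace smoothness by a tangency
condition, under which the extremal varieties turn out to be smooth \cite{cc}.
J.M. Landsberg and L. Manivel studied one singular example, the sextonionic plane
\cite{lm}. Our main tool is a finiteness property of the triangles inscribed in $X$.
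It gives the bound and the degree of $\Sec(X)$ without the connectedness theorem.
Homogeneity is then obtained with the linear maps introduced by Chaput.

\section{Preliminary facts about projections and two examples}

Throughout, $X\subset\p^m=\p V$ is an irreducible, reduced and non-degenerate complex
projective variety of dimension $n\geq1$. Affine cones are denoted by a hat, and
$T_x\subset V$ is the Zariski tangent space to $\hat X$ along $x\in X$. The variety
$\Sec(X)$ is the closure of the union of the lines joining two distinct points of $X$.
We set
$$S(X)=\Sec(X)\cup\bigcup_{x\in X}\p T_x .$$
This set is closed, and equals $\Sec(X)$ if $X$ is smooth. The projection from a point
embeds $X$ in $\p^{m-1}$ exactly when this point is outside $S(X)$. So we call $X$
{\it projectable} if $S(X)\neq\p^m$.

A {\it Severi variety} will be a projectable variety, singular or not, such that
$m=\frac32n+2$ and $\Sec(X)$ is a hypersurface. Proposition \ref{lcibound} shows that
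for smooth varieties this is the usual notion.

\begin{lemm}\label{infinity}
Let $x_k\in\hat X$ be a sequence with $|x_k|\to\infty$ and $[x_k]\to b\in X$. If
$p_k\to p$ in $V$ and $x_k-p_k\in\hat X$ for all $k$, then $p\in T_b$.
\end{lemm}

\dem We may assume that $u_k=x_k/|x_k|$ tends to a vector $u$, which represents $b$.
If $f$ is a homogeneous polynomial vanishing on $X$, then
$$0=|x_k|\,\big(f(u_k)-f(u_k-p_k/|x_k|)\big)\longrightarrow df_u(p).$$
\fin

\begin{prop}\label{lcibound}
Let $X$ be a projectable local complete intersection. Then $m\geq\frac32n+2$, and if
equality holds, $X$ is a Severi variety.
\end{prop}

\dem We adapt Zak's argument. The triples $(x,y,\ell)$, with $\ell$ a line of $\p^m$
and $x,y\in\ell$, form a smooth variety of dimension $2m$. Let $Z$ be the subset where
$x,y\in X$, and $\ell\subset\p T_x$ in case $x=y$. It is locally defined by $2(m-n)$
equations. This is clear where $x\neq y$. Near the diagonal, write $y=x+\lambda u$ in an
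affine chart, with $u$ the direction of $\ell$. If $f_1,\dots,f_{m-n}$ generate the ideal
of $X$, the equations are $f_i(x)$ and $(f_i(x+\lambda u)-f_i(x))/\lambda$.

Hence all the components of $Z^+=\{(x,y,\ell,p):(x,y,\ell)\in Z,\ p\in\ell\}$ have
dimension at least $2n+1$. The image of $Z^+$ in $\p^m$ is $S(X)$. Let $p$ be a general
point of a component of $S(X)$, so that $p\notin X$, and let $H\subsetneq V$ be the
tangent space to the cone over $S(X)$ at $p$. The fibre of $Z^+$ over $p$ has dimension
at least $2n+2-m$. The coordinate $x$ is finite-to-one on it, because the line $(xp)$
meets $X$ in a finite set. Let $\Sigma\subset X$ be the image of a component of maximal
dimension of this fibre.

We have $T_x\subset H$ for every $x\in\Sigma$. Indeed, if $x=y$, then $\p T_x$ is a
linear space through $p$ contained in $S(X)$. If $x\neq y$, choose vectors such that
$p=x+y$. Then $\hat X+y$ lies in the cone over $S(X)$, and its tangent space at $p$
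is $T_x$.

Now consider the map $\hat\Sigma\times\hat X\to V$, $(x,z)\mapsto x-z$. Its image lies
in the cone over $\Sec(X)$, but not in $H$. By lemma \ref{infinity}, its fibres over
$V-H$ are bounded, hence finite. Therefore
$$m-1\geq\dim\Sec(X)\geq\dim\Sigma+n+1\geq3n+3-m,$$
and both assertions follow. \fin

\begin{coro}
An irreducible and reduced local complete intersection $X^n\subset\p^m$ with
$3n>2(m-1)$ is linearly normal.
\end{coro}

Let us now describe some singular Severi varieties.

\medskip
\noindent{\bf First example.} Let $V_0$ be the space of symmetric $3\times3$ matrices, of
all $3\times3$ matrices, or of skew-symmetric $6\times6$ matrices. Set accordingly
$(r,k)=(1,3)$, $(2,3)$ or $(4,6)$. The non-zero matrices of minimal rank form a smooth
Severi variety $X_0$ of dimension $2r$, whose secant variety consists of the
non-invertible matrices. For $j\geq1$, let $X\subset\p(V_0\oplus(\C^k)^j)$ be the
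closure of
$$\{[v,y_1,\dots,y_j]\ :\ v\in\hat X_0-\{0\},\ \ vy_1=\dots=vy_j=0\}.$$
With $t=jk/3$, we have $n=2r+2t$ and $m=3r+3t+2$. The kernels of two general elements
of $\hat X_0$ span $\C^k$, so $\Sec(X)$ is the cone over $\Sec(X_0)$. This cone contains
every tangent space to $X$. This is clear where $v\neq0$. Where $v=0$, some $y_i$ is not
zero, and a tangent vector satisfies $\dot vy_i=0$. So $X$ is a Severi variety. The case
$r=4$, $j=1$ is the sextonionic plane of \cite{lm}.

\medskip
\noindent{\bf Second example.} Let $\mathcal C=\p(1,1,1,2,2,2)$, with coordinates
$\xi_1,\xi_2,\xi_3$ of weight $1$ and $y_1,y_2,y_3$ of weight $2$. The monomials
$v_{ij}=\xi_i\xi_j$ and $y_i$ embed it in $\p^8$ as the cone over the Veronese surface
with vertex the plane $\xi=0$. Let
\begin{equation}\label{eqf}
f=\xi_1f_1(y)+\xi_2f_2(y)+\xi_3f_3(y)+(\mbox{terms of degree at least 3 in }\xi)
\end{equation}
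be homogeneous of weight $2e+1\geq3$, {\it where $f_1,f_2,f_3$ have no common zero in
$\p^2$}. Then $f$ is irreducible: in a factorisation $f=f'f''$, the factor of even
weight has no zero on the vertex, so it is constant. Let $X_f\subset\mathcal C$ be
defined by $f$. It is a non-degenerate fourfold of degree $4e+2$ containing the vertex.

At a point $b$ of the vertex, the equations $\xi_jf=0$ show that a tangent vector
satisfies $\sum_if_i(b)\dot v_{ij}=0$ for all $j$. So $S(X_f)$ lies in the cubic
$\det v=0$. Near $b$, one can solve $f=0$ for one of the $\xi_i$, so that $X_f$ is
analytically $(\C^2/\pm1)\times\C^2$. Away from the vertex, $X_f$ is a divisor in a
smooth variety. Thus $X_f$ has only {\it hypersurface singularities}, meaning that
$\dim\p T_x\leq n+1$ for all $x$. By proposition \ref{lcibound} it is a Severi variety.

The canonical sheaf of $X_f\subset\p^8$ is ${\cal O}(e-4)$. For general $f$, it is smooth
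away from the vertex, and so of general type when $e\geq5$. Subvarieties of cones over
the Veronese surface are classical examples of secant defective varieties
(cf \cite{ccr}); the point here is the control of all the tangent spaces.

\medskip
Projectability cannot be weakened to $\Sec(X)\neq\p^m$ in what follows. The symmetric
$5\times5$ matrices of rank at most $2$ give $n=8$ and $m=14$, and their secant variety
is a quintic.

\section{The secant cubic and homogeneity}

In this section $X$ is projectable and $S=\Sec(X)$ is a hypersurface, with reduced
equation $F$ of degree $d$. Let $\Omega\subset V\times V$ be the open set of pairs of
independent vectors spanning a line not contained in $S(X)$. We set
$$\T=\{(p,q)\in\Omega\ :\ F(p)=F(q)=F(p-q)=0\},$$
$$\mu:\hat X^3\to V\times V,\qquad\mu(x,y,z)=(x-y,x-z).$$
Up to a scalar, a point of $\T$ is a line not contained in $S(X)$, with an ordered triple
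of distinct points of $S$ on it. A preimage under $\mu$ can be thought of as a triangle
inscribed in $X$ whose sides pass through these three points.

\begin{prop}\label{triangles}
The map $\mu:\mu^{-1}(\Omega)\to\T$ is proper with finite fibres. We have $d\geq3$ and
$m\geq\frac32n+2$. If $m=\frac32n+2$, this map is surjective.
\end{prop}

\dem Suppose that $\mu(x_k,y_k,z_k)\to(p,q)\in\Omega$ and that the triples are unbounded.
Then $x_k$ is unbounded, and lemma \ref{infinity} gives a point $b\in X$ with
$p,q\in T_b$. This contradicts the definition of $\Omega$. So the map is proper. Its
fibres are compact and affine, hence finite.

Since $X$ is non-degenerate, it is not contained in the vertex of $S$, so the join of
$S$ and $X$ is $\p^m$. Thus there are $x,y,z\in\hat X$ whose sum is outside the cone over
$S(X)$. They are independent, and $\mu(x,-2y,-2z)\in\Omega$. So $\mu^{-1}(\Omega)$ is not
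empty. It follows that $d\geq3$, and that the image of $\mu^{-1}(\Omega)$ is a closed
subvariety of $\T$ of dimension $3n+3$.

The map from $\T/\C^*$ to the Grassmannian of lines has finite fibres, and $\T$ is
defined by three equations in $\Omega$. So each component of $\T$ has dimension $2m-1$
and dominates the Grassmannian. The monodromy group of the $d$ points of $S$ on a
general line is the full symmetric group (apply \cite[III.1]{acgh} to a general plane
section). Hence $\T$ is irreducible. We get $3n+3\leq2m-1$, with surjectivity in case of
equality. \fin

From now on $X$ is a Severi variety. For general $s\in\hat S$, let $\Pi_s$ be the closure
of the set of smooth points of $\hat S$ with the same tangent hyperplane as $s$. It is a
linear subspace of $V$, by the linearity of the general fibre of the Gauss map
(cf \cite[I.2]{zak}).

\begin{lemm}\label{gauss}
Let $s\in\hat S$ be general. If $s=u-w$ with $u,w\in\hat X$, then $u,w\in\Pi_s$.
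\end{lemm}

\dem By Terracini's lemma, for $(u,w)$ in a dense open subset of $\hat X^2$, the tangent
space to $\hat S$ at $u-w$, and at a general point of $\langle u,w\rangle$, is $T_u+T_w$.
The conclusion holds for such pairs. They are dense in the fibre of
$(u,w)\mapsto u-w$ over a general $s$, and $\Pi_s$ is closed. \fin

\begin{theo}\label{cubic}
$S$ is a cubic, and it is singular along $X$.
\end{theo}

\dem Let $z\in\hat X$ be general. We first show that $S$ has multiplicity at least $d-1$
at $z$. Otherwise a general line through $z$ meets $S$ transversally at two other
points. This gives $(p,q)\in\T$ with $q-p=z$ and $\partial_zF(p)\neq0$.

Let $x'\in\hat X$ be general, and $\Pi=\Pi_{z+x'}$. For all but finitely many
$\varepsilon$, lemma \ref{gauss} applies to $z+\varepsilon x'$, and
$\Pi_{z+\varepsilon x'}=\Pi$. The polynomial $\alpha\mapsto F(\alpha p+z)$ is not zero
and vanishes at $1$. So $\alpha\mapsto F(\alpha p+z+\varepsilon x')$ has a root
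$\alpha_\varepsilon$ tending to $1$ as $\varepsilon\to0$. By proposition \ref{triangles},
for small $\varepsilon$ we can write
$$(\alpha_\varepsilon p,\ \alpha_\varepsilon p+z+\varepsilon x')
=\mu(x_\varepsilon,u_\varepsilon,w_\varepsilon).$$
Then $u_\varepsilon-w_\varepsilon=z+\varepsilon x'$, so $u_\varepsilon\in\Pi$. By
properness, a sequence of these triples converges to some $(x,u,w)\in\mu^{-1}(p,q)$, and
$u\in\Pi$. The linear space $\Pi$ lies in $\hat S$ and contains $z$, $x'$ and $u$.
Therefore
$$\partial_zF(x'-u)=0.$$

The set $\mu^{-1}(p,q)$ is finite and does not depend on $x'$. As $\hat X$ is
irreducible, one of its elements $(x,u,w)$ satisfies this equation for all
$x'\in\hat X$. Taking $x'=x$ gives $\partial_zF(p)=0$, a contradiction.

So the partial derivatives of $F$, of degree $d-1$, have multiplicity at least $d-2$
along $X$. If $d\geq4$, then $2(d-2)>d-1$, so they vanish on all secant lines and hence
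on $S$. This is impossible. Thus $d=3$, and $S$ has multiplicity at least $2$ along $X$.
\fin

We also write $F$ for the associated symmetric trilinear form, and $v^*=F(v,v,\cdot)$.
Let $R=\{v:F(v,\cdot,\cdot)=0\}$, so that $\p R$ is the vertex of $S$. Let
$\pi:V\to V_0=V/R$ be the quotient map, and let $X_0\subset\p V_0$ be the closure of the
image of $X$. The form $F$ descends to $V_0$, where it defines $S_0=\Sec(X_0)$. Let
$Y\subset\p V_0^*$ be the dual variety of $S_0$. It is non-degenerate, because $S_0$ is
not a cone.

Following \cite[section 2]{chaput}, we attach to $w\in V_0$ the linear map
$$L_w:V_0\to V_0^*,\qquad L_w(v)=2F(w)F(w,v,\cdot)-3F(w,w,v)\,w^*.$$
For $p\in\hat S_0$ and $x\in\hat X_0$, the relations $F(p)=0$ and $x^*=0$ give
\begin{equation}\label{eqL}
F(p+x)=3p^*(x),\qquad L_{p+x}(x)=-F(p+x)\,p^*.
\end{equation}

\begin{prop}\label{iso}
If $F(w)\neq0$, then $L_w$ is invertible and maps $X_0$ onto $Y$.
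\end{prop}

\dem A general $x\in\hat X_0$ can be rescaled so that $3w^*(x)=F(w)$. Then $F(w-x)=0$,
and (\ref{eqL}) shows that $L_w(x)\in\hat Y$. So $L_w(\hat X_0)\subset\hat Y$.

Now let $(w,p)$ be general in $V\times\hat S$. The line $(pw)$ is not contained in $S(X)$
and meets $S$ in three distinct points. By proposition \ref{triangles}, it is spanned by
$p=x-y$ and $x-z$ for some $x,y,z\in\hat X$. By lemma \ref{gauss}, $x\in\Pi_p$, so
$w=p'+z'$ with $p'\in\Pi_p$ and $z'\in\hat X$. The form $p'^*$ is a multiple of $p^*$, and
it is not zero since $F(w)\neq0$. Projecting to $V_0$ and using (\ref{eqL}), we see that
$L_w(\hat X_0)$ is dense in $\hat Y$ for general $w\in V_0$. As $Y$ is non-degenerate,
this proves the proposition for general $w$.

It follows that $\Sec(Y)$ is a cubic singular along $Y$. Let $F^*$ be its equation. There
is a non-zero polynomial $\lambda$ such that
$$F^*(L_w(v))=\lambda(w)F(v)$$
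for general $w$, and hence for all $w$. Since $L_w(w)=-F(w)w^*$, we get
$\lambda(w)=-F(w)^2F^*(w^*)$. If $w\in\hat S_0$, then $w^*\in\hat Y$, so the sextic
$F^*(w^*)$ vanishes doubly along $S_0$. Thus $\lambda$ is a non-zero multiple of $F^4$.

If $F(w)\neq0$, the kernel of $L_w$ therefore lies in the vertex of $\hat S_0$, which is
zero. The inclusion $L_w(X_0)\subset Y$ is then an equality, as the dimensions agree.
\fin

\begin{coro}\label{homog}
$X_0$ is homogeneous under its group of linear automorphisms. In particular, it is
smooth.
\end{coro}

\dem Let $x,x'$ be any non-zero vectors of $\hat X_0$. As $Y$ is non-degenerate, there is
$p\in\hat S_0$ with $p^*(x)p^*(x')\neq0$. By (\ref{eqL}) and proposition \ref{iso}, the
map $L_{p+x'}^{-1}L_{p+x}$ preserves $X_0$ and sends $[x]$ to $[x']$. \fin

\section{Classification of the secant varieties}

We can now prove the main result.

\begin{theo}\label{main}
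Let $X^n\subset\p^m$ be a Severi variety with arbitrary singularities. Then $\Sec(X)$ is
a cubic, whose vertex $\p R$ has dimension $3t-1$ for some integer $t\geq0$. The
projection of $X$ from $\p R$ is a variety $X_0$ of dimension $2r=n-2t$ in the following
list, and $\Sec(X)$ is the cone over $\Sec(X_0)$:
\begin{itemize}
\item $r=1$: the Veronese surface in $\p^5$;
\item $r=2$: the Segre variety $\p^2\times\p^2$ in $\p^8$;
\item $r=4$: the Grassmannian $G(2,6)$ in $\p^{14}$;
\item $r=8$: the closed orbit of $E_6$ in $\p^{26}$.
\end{itemize}
If $t=0$, then $X=X_0$. If $t>0$, the singular locus of $X$ has positive dimension.
\end{theo}

In particular, a Severi variety which has at most isolated singularities, or whose secant
variety is not a cone, is one of the four classical ones.

\medskip
\dem By corollary \ref{homog}, $X_0$ is smooth, so $S(X_0)=S_0$ and proposition
\ref{triangles} applies to $X_0$. Let $\T_0$ be the corresponding variety of pairs. A
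general point of $\T_0$ lifts to $\T$, since its line passes through a general point of
$\p V_0$. So it comes from $\hat X^3$, and hence from $\hat X_0^3$. Comparing dimensions
as in proposition \ref{triangles}, we get $\dim\p V_0=\frac32\dim X_0+2$.

Thus $X_0$ is a smooth homogeneous Severi variety, and these are the four varieties of
the list (\cite[section 3]{chaput}, or \cite[IV.4.7]{zak}). Moreover
$\dim R=\frac32(n-2r)=3t$, where $t$ is an integer because $n$ is even.

For the last assertion, suppose $t>0$. We set $B=X\cap\p R$ and, for $p\in\hat S$,
$$\Lambda_p=\{b\in B\ :\ p\in T_b\}.$$

\begin{lemm}\label{Lambda}
For every $p\in\hat S$, the closed set $\Lambda_p$ is non-empty, of dimension at least
$t-1$.
\end{lemm}

\dem By semicontinuity of the fibre dimension of a projective morphism, we may take $p$
general. The set $\{x\in\hat X:x-p\in\hat X\}$ then has dimension $2n+2-m=r+t$. It is
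mapped by $\pi$ to the analogous set for $X_0$ and $\pi(p)$, which has dimension $r$. So
some fibre has dimension at least $t$. This fibre lies in a translate of $R$. Its points
at infinity form a subset of $B$ of dimension at least $t-1$, which is contained in
$\Lambda_p$ by lemma \ref{infinity}. \fin

If $b\in B$ is a smooth point of $X$, then $T_b$ is the tangent cone to $\hat X$ at $b$,
so that $\pi(T_b)\subset\hat X_0$. Hence $\Lambda_p\subset\Sing X$ for general $p$. The
irreducible cubic $S$ is thus covered by the proper linear subspaces $\p T_b$ with
$b\in\Sing X$, and there must be infinitely many of them. This proves the theorem. \fin

\section{Local complete intersections}

For local complete intersections, the possible values of $r$ and $t$ are much more
restricted.

\begin{theo}\label{lci}
Let $X$ be a singular Severi variety which is a local complete intersection.
\begin{itemize}
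\item[a:] $X_0$ is the Veronese surface, and $\dim\Sing X\geq n-2$.
\item[b:] If $X$ has only hypersurface singularities, or if $n\leq8$, then $X$ is one of
the fourfolds $X_f$ of section 1.
\end{itemize}
\end{theo}

Together with proposition \ref{lcibound} and theorem \ref{main}, this gives the

\begin{coro}
Among the projectable varieties $X^n\subset\p^m$ with $m\leq\frac32n+2$:
\begin{itemize}
\item the local complete intersections which are smooth in codimension two are the four
smooth Severi varieties;
\item those with at most hypersurface singularities are these four varieties and the
fourfolds $X_f\subset\p^8$.
\end{itemize}
\end{coro}

We keep the notation of section 3, with $t\geq1$. The conormal sheaf $N^*$ of $X$ is
locally free. For $a\in V_0$, the quadric $Q_a(v)=F(v,v,a)$ contains $X$, and so defines
a section $\theta(a)$ of $N^*(2)$. We write $\theta_b(a)$ for its value at $b\in B$. If
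$I\subset\m_b$ are the local ideals of $X$ and of $b$, this value is the class of $Q_a$
in $I/\m_bI$. As $Q_a\in\m_b^2$, {\it the variety $X$ is singular at every $b\in B$ with
$\theta_b\neq0$}.

We use the classical model of the four cubics (cf \cite[IV.4]{zak}). The space $V_0$
consists of the Hermitian $3\times3$ matrices over the complex composition algebra $\A$
of dimension $r$. The form $F$ is the determinant, and $\hat X_0=\{v:v^*=0\}$. The group
preserving $F$ is transitive on $\hat S_0-\hat X_0$ and on each non-zero level set of
$F$. So its Lie algebra $\g$ satisfies $\g u=\ker u^*$ for every $u\notin\hat X_0$. We
write
$$v=\left(\begin{array}{cc}M&\sigma\\ \bar\sigma^T&\tau\end{array}\right),\qquad
\tilde M=\mathrm{tr}(M)\,\mathrm{Id}-M,$$
with $M$ Hermitian of size $2$, $\sigma\in\A^2$ and $\tau\in\C$. The quadrics $Q_a$ are
spanned by $\det M$ and by the coordinates of $\tilde M\sigma$ and of
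$\tau M-\sigma\bar\sigma^T$. These correspond to $a$ in the blocks $\tau$, $\sigma$ and
$M$ respectively. Finally, $M(\tilde Ms)=\tilde M(Ms)=(\det M)s$ for $s\in\A^2$.

We need two lemmas on $\theta$.

\begin{lemm}\label{kernel}
Let $b\in B$. If $\pi(T_b)$ contains a vector $u\notin\hat X_0$, then
$\ker\theta_b=\ker u^*$. In particular $\theta_b\neq0$.
\end{lemm}

\dem We work on $\hat X$, at a vector representing $b$, and lift $u$ to $T_b$. Let $(e_i)$
be a basis of $V_0$ and $g\in\g$. The identity $F(v,v,gv)=0$ gives the relation
$\sum_i(gv)_i\,\theta(e_i)=0$ in the free module $I/I^2$. The coefficients $(gv)_i$ vanish
at $b$. So differentiating along $u$ gives $\theta_b(gu)=0$, and
$\ker u^*\subset\ker\theta_b$.

Conversely, suppose $Q_a\in\m_bI$. On the line $b+\varepsilon u$, the elements of $I$
vanish to order at least two, so $Q_a$ vanishes to order at least three. As
$Q_a(b+\varepsilon u)=\varepsilon^2u^*(a)$, we get $u^*(a)=0$. \fin

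\begin{lemm}\label{local}
Let $b\in B$ be a point at which $\det M\notin\m_bI$.
\begin{itemize}
\item[(i)] Every component of $B$ through $b$ has dimension at least $n-r-1$.
\item[(ii)] If $a$ is in the block $\sigma$, the zero set of $\theta(a)$ in $B$ is defined
near $b$ by one equation.
\item[(iii)] If $r=1$, then $\theta_b$ has rank one.
\end{itemize}
\end{lemm}

\dem Let $P$ be the local ring of $\p^m$ at $b$, and ${\cal O}=P/I$. The ideal $I$ is
generated by a regular sequence $\det M,g_2,\dots,g_{m-n}$. The operators $M$ and
$\tilde M$ on $\A^2$ form a matrix factorisation of $\det M$. Taken alternately, they
define a doubly infinite exact complex of free $P/(\det M)$-modules (cf \cite{eisenbud}).
Such a complex remains exact modulo a non-zero-divisor, by the long exact homology
sequence. So it remains exact over ${\cal O}$. Since $\tilde M\sigma=0$ on $X$, there is
$s\in\A^2\otimes P$ such that $\sigma\equiv Ms$ modulo $I$.

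On $X$ we also have $\tau M_{11}=|\sigma_1|^2$ and $|M_{12}|^2=M_{11}M_{22}$, where
$|\cdot|^2$ is the multiplicative quadratic form of $\A$. Substitute
$\sigma_1=M_{11}s_1+M_{12}s_2$ and cancel $M_{11}$ in the domain ${\cal O}$. This gives
$$\tau\equiv M_{11}|s_1|^2+2\langle s_1,M_{12}s_2\rangle+M_{22}|s_2|^2\pmod I.$$
So $B$ is defined in $\p^m$, near $b$, by the $r+2$ coordinates of $M$ and the $m-n-1$
functions $g_i$. This proves (i).

For $b'\in B$ near $b$, the matrix $M$ vanishes at $b'$, so
$\tilde M\sigma\equiv(\det M)s$ modulo $\m_{b'}I$. As $\det M\notin\m_{b'}I$, the section
$\theta(a)$ of (ii) vanishes exactly where a fixed linear combination of the coordinates
of $s$ does.

If $r=1$, we have in addition, modulo $\m_bI$,
$$\tau M-\sigma\sigma^T\equiv(s^TMs)M-Mss^TM
=(\det M)\left(\begin{array}{cc}s_2^2&-s_1s_2\\-s_1s_2&s_1^2\end{array}\right).$$
So all the $\theta_b(a)$ are multiples of the class of $\det M$, which proves (iii). \fin

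\noindent\underline{\bf Proof of theorem \ref{lci}:} Fix a non-zero $a$ in the block
$\sigma$. Choose $p_1\in\hat S$ with $\pi(p_1)=\mathrm{diag}(1,1,0)$, and
$b\in\Lambda_{p_1}$. The form $p_1^*$ is a non-zero multiple of the coordinate $\tau$. So
by lemma \ref{kernel}, $\theta_b(a)=0$ and lemma \ref{local} applies at $b$. Let $B_0$ be
a component of $B$ through $b$, and let $\Delta\subset B_0$ be the zero set of
$\theta(a)$. Then
$$\dim\Delta\geq\dim B_0-1\geq n-r-2=r+2t-2.$$

Now choose $p\in\hat S$ with $p^*(a)\neq0$. By lemma \ref{kernel}, $\theta(a)$ vanishes
nowhere on $\Lambda_p$. So $\Delta$ and $\Lambda_p$ are disjoint closed subsets of
$\p R=\p^{3t-1}$. As $\dim\Lambda_p\geq t-1$, we get $\dim\Delta\leq2t-1$. Hence
\begin{equation}\label{eqdim}
r=1,\qquad\dim B_0=2t=n-2,\qquad\dim\Delta=2t-1.
\end{equation}
Since $X$ is singular along $B_0-\Delta$, this proves a.

\medskip
We now assume the hypothesis of b. It implies that
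\begin{equation}\label{eqhyp}
\dim\p T_b\leq n+1\ \mbox{ for all }b\in B\mbox{ such that }\theta_b=0.
\end{equation}
This has to be checked only when $n\leq8$, that is $t\leq3$. If $\theta_b=0$, then
$\pi(T_b)\subset\hat X_0$ by lemma \ref{kernel}. The Veronese surface contains no line, so
$\dim\p T_b\leq3t\leq2t+3=n+1$.

{\it The variety $X$ is singular along all of $B$.} The set $B$ is defined in $X$ by the
three diagonal entries of $v$, so its components have dimension at least $2t-1$. Consider
the pencil $e_1(\alpha e_2+\beta e_3)$ in $V_0=S^2\C^3$, and lift it to a line of $S$. Its
members have rank two, and their tangent hyperplanes are distinct. By lemma \ref{kernel},
the sets $\Lambda_{p'}$ for $p'$ on this line are pairwise disjoint. Their union is
therefore a closed set of dimension at least $t$, on which $\theta$ does not vanish. It
meets every component of $B$ in $\p^{3t-1}$. So $\theta\neq0$ on a dense subset of $B$,
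and $B\subset\Sing X$.

{\it On the reduced scheme $B$, the image of $\theta$ lies in a line subbundle $\cal L$ of
$N^*(2)$.} The squares span $S^2\C^3$. So if $\theta_b\neq0$, lemma \ref{local} applies
after a change of basis of $\C^3$, and $\theta_b$ has rank one. On this open set we take
for $\cal L$ the image of $\theta$. The subset of $B$ where $\dim\p T_b=n+1$ is also open,
since $B\subset\Sing X$. There we take the kernel of $N^*(2)\to\Omega^1_{\p^m}(2)$, which
has constant rank one and contains the image of $\theta$. The two definitions agree, and
by (\ref{eqhyp}) the two open sets cover $B$.

{\it We have $t=1$.} We use two facts on a local complete intersection $W$ of pure
dimension $n$.
\begin{itemize}
\item If $W$ is closed in $\p^N$, then $H^i(\p^N,\C)\to H^i(W,\C)$ is bijective for
$i\leq2n-N$ (\cite{ogus}, \cite[section 9]{fl}).
\item If $W$ is affine, then $H^i_c(W,\C)=0$ for $i<n$. This is Artin's vanishing theorem
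for the perverse sheaf $\C_W[n]$ (cf \cite[chapter 5]{dimca}).
\end{itemize}
Suppose $t\geq2$, so that $n\geq6$. The variety $X$ embeds in $\p^{m-1}$, and
$2n-(m-1)=t$. So $H^2(X,\C)$ is spanned by the hyperplane class $h$. The set $X-B$ is the
union of the three affine open sets $v_{ii}\neq0$. By the Mayer--Vietoris sequence,
$H^i_c(X-B,\C)=0$ for $i<n-2$, and in particular for $i=3$. So $H^2(B,\C)$ is also spanned
by $h$, and $c_1({\cal L})=\kappa h$ for some number $\kappa$.

The section $\theta(a)$ of $\cal L$ has no zero on $\Lambda_p$, which contains a complete
curve. Hence $\kappa=0$. But by (\ref{eqdim}), the same section cuts a non-zero effective
divisor on $B_0$, so that $\kappa\neq0$. This contradiction shows that $t=1$.

{\it The equation of $X$.} Now $X$ is a prime divisor in the cone $\mathcal C$ of
section 1, and it contains the vertex by (\ref{eqdim}). It is defined by an irreducible
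weighted homogeneous polynomial $f(\xi,y)$. Along its vertex, $\mathcal C$ is locally
$(\C^3/\pm1)\times\C^2$, which is not Gorenstein. As $X$ is Gorenstein, it cannot be a
Cartier divisor there, so $f$ has odd weight. This weight is at least $3$ because $X$ is
non-degenerate.

Write $f$ as in (\ref{eqf}). The ideal of $X$ in $\mathcal C$ is generated by the
$\xi_jf$. If $f_1,f_2,f_3$ vanished at a point $b$ of the vertex, these generators would
lie in $\m_b^2$, as do the equations of $\mathcal C$. Then $T_b=V$, and $X$ would not be
projectable. So the $f_i$ have no common zero, and $X=X_f$. \fin

Two questions are left open. First, we have not excluded singular Severi varieties of
dimension $n\geq10$ which are local complete intersections. Such a variety would project
onto the Veronese surface and would have a singular point violating (\ref{eqhyp}).
Second, theorem \ref{main} determines $\Sec(X)$ and $X_0$, but does not list all the
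varieties $X$ lying over a given $X_0$. The first example of section 1 realises every
$t\geq1$ for $r=1,2$, and every even $t\geq2$ for $r=4$. We do not know whether $t$ can be
odd for $r=4$, or positive for $r=8$.

\end{document}
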